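\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{}
\newtheorem{question}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\title[The Noether inequality for Chern numbers]{The Noether inequality for Chern numbers of minimal $n$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

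\begin{document}

\begin{abstract}
For the Chern numbers of smooth minimal $n$-folds of general type we establish the inequality
$$c_2\cdot K^{n-2}\le C\,n^2\log n\cdot K^n,$$
where $C$ is an absolute constant. The exponent $2$ is optimal. The same bound holds for Fano manifolds and for polarized Calabi--Yau manifolds.
\end{abstract}
\maketitle

\section{\bf Introduction}

Written in Chern numbers, Noether's inequality for minimal surfaces of general type reads $c_2\le 5K^2+36$. It bounds their geography on the side opposite to the Miyaoka--Yau inequality. The latter is known in every dimension with its exact constant: $c_2\cdot K^{n-2}\ge \frac{n}{2n+2}K^n$. On the Noether side one is led to the following

\begin{question}\label{Q}
Let $N_n$ be the least constant such that
$$c_2(X)\cdot K_X^{n-2}\le N_n\,K_X^n$$
for all smooth projective minimal $n$-folds $X$ of general type. How does $N_n$ grow with $n$?
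\end{question}

This is a quantitative form of B. Hunt's problem \cite{Hunt} of bounding Chern ratios. The earlier work closest to it is the following.

\begin{itemize}
\item J. Koll\'ar and T. Matsusaka (1983, \cite{KM}) bounded the Hilbert polynomial of a polarized manifold in terms of its dimension and its two leading coefficients.

\item Y. Hu (2018, \cite{Hu}) proved $K^3\ge\frac43\chi(\omega)-2$ for Gorenstein minimal 3-folds of general type. This gives $N_3=36$. The value $N_2=35$ is classical.

\item R. Du and H. Sun (2022, \cite{DS}) showed that Chern ratios are bounded in each dimension when $K$ or $-K$ is ample. Reverse Miyaoka--Yau inequalities were also given by P. Li and F. Zheng \cite{LZ}.
\end{itemize}

The method of the last item passes through a very ample multiple $mK$ and gives a constant of order $m^2n^2$. Since $m$ may have to be as large as $n+2$ (see \ref{examples}), it stops at $n^4$ even if Fujita's very ampleness conjecture is granted. We show that the true growth is $n^{2+o(1)}$.

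\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $X$ be a smooth projective variety of dimension $n\ge2$ and $L$ a nef and big divisor. Assume that $L=K_X$, or $L=-K_X$, or $K_X\equiv0$. Then
$$c_2(X)\cdot L^{n-2}\le C\,n^2\log n\cdot L^n .$$
Moreover
$$\tfrac12(3n^2+11n+12)\le N_n\le C\,n^2\log n .$$
\end{thm}

\begin{rem}
The exponent $2$ is optimal in all three cases, by the examples in \ref{examples}. We do not know whether the factor $\log n$ is needed, and we do not determine $N_n$ exactly.
\end{rem}

The proof rests on a Riemann--Roch type inequality whose dependence on the dimension is of the correct order.

\begin{thm}\label{sections}
Let $X$ be a smooth projective $n$-fold, $L$ a big and semiample divisor and $M$ an effective divisor. Then
$$h^0(X,M)\le\frac{L^n}{n!}\Bigl(\frac{M\cdot L^{n-1}}{L^n}+8n\Bigr)^n .$$
\end{thm}

Already on $\PP^n$, the number $8n$ cannot be replaced by anything smaller than $\frac{n+1}2$.

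The method controls the whole Hilbert polynomial. Its roots need not lie in the strip predicted by V. Golyshev \cite{Gol}, as shown in \cite{BGM}. As an application we obtain an analogue of B. Braun's bound \cite{Braun} for Ehrhart polynomials.

\begin{cor}\label{roots}
There is an absolute constant $C$ such that, for $(X,L)$ as in Theorem \ref{main}, every complex root of $\chi(X,tL)$ has absolute value at most $C\,n^2\log n$, and $|\chi(\OO_X)|\le C^nL^n$.
\end{cor}

For $n\ge4$, roots of absolute value at least $n^2/4$ occur in all three cases.

\begin{setup}\label{notation}{\bf The set up.}
Varieties are defined over $\mathbb C$, except where we reduce modulo $p$. Throughout, $X$ is smooth and projective of dimension $n\ge1$, and $L$ is a big and semiample divisor. We put $d=L^n$.

Fix $m_0>0$ such that $|m_0L|$ is free and defines a birational morphism $\varphi$ onto a normal variety. Let $U\subset X$ be the open set on which $\varphi$ is an isomorphism. Let $W\subset X$ be a subvariety of dimension $w>0$ which meets $U$. Then $L^w\cdot W$ is a positive integer. By Serre vanishing on $\varphi(X)$, for large multiples $m$ of $m_0$ the restriction map $H^0(X,mL)\to H^0(W,mL)$ has rank
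\begin{equation}\label{rank}
(L^w\cdot W)\frac{m^w}{w!}+O(m^{w-1}).
\end{equation}
\end{setup}

\noindent{\bf Notations}
\begin{tabbing}
aaaaaaaaaaaaaa \= \kill
$\mm_x$, $I_W$ \> the ideals of a point $x$ and of a subvariety $W$\\
$\mm_x^{[q]}$ \> the ideal generated by the $q$-th powers of elements of $\mm_x$\\
$\JJ(\Delta,\fa^\alpha\fb^\beta)$ \> the multiplier ideal\\
$\td_j$ \> the $j$-th Todd class of $X$\\
$\equiv$, $\sim_\QQ$ \> numerical and $\QQ$-linear equivalence\\
lc, klt \> log canonical, Kawamata log terminal
\end{tabbing}

\section{\bf Reduction to a local problem and the bounds for $h^0$}

\begin{setup}\label{admissible}{\bf Admissible integers.}
We call a positive integer $c$ {\it admissible} if the following holds. Outside any countable union of proper closed subsets of $X$ there is a point $x$, together with an effective $\QQ$-divisor $\Delta\sim_\QQ c'L$, $c'<c$, such that $(X,\Delta)$ is lc at $x$ and $\{x\}$ is an lc centre.
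\end{setup}

\begin{setup}\label{known}{\bf Known results.}
We need two facts about characteristic $p$. The letter $q$ denotes a power of $p$.

\begin{itemize}
\item[(a)] For a fixed ideal $\fa$ and a fixed exponent $t$, the multiplier ideal $\JJ(\fa^t)$ on a smooth variety reduces to the test ideal $\tau(\fa^t)$ at all closed points of a dense open subset of the base of a model \cite[Theorem 6.8]{HY}. If $\tau(\fa^t)$ is trivial at a smooth point $x$, then $\fa^{\lceil tq\rceil}\not\subset\mm_x^{[q]}$ for all large $q$. Otherwise $\fa^{\lceil tq\rceil}\subset\mm_x^{[q]}$ for all $q$. See \cite[\S2]{BMS}.

\item[(b)] In any characteristic, if $D$ is big and $L$ is nef, then
$$\vol(D)\,(L^n)^{n-1}\le(D\cdot L^{n-1})^n.$$
For nef $D$ this is the Hodge type inequality of \cite[\S1.6]{Laz}. The general case follows by Fujita approximation \cite{TakF}.
\end{itemize}
\end{setup}

\begin{setup}\label{key}{\bf Key inequalities.}
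Let $c$ be admissible and let $M$ be a divisor on $X$. We shall prove:
\begin{align}
h^0(M)&\le\frac d{n!}\Bigl(\frac{M\cdot L^{n-1}}d+c\Bigr)^n
&&\text{if }h^0(M)>0,\label{upper}\\
h^0(K_X+M)&\ge\frac{(M-cL)^n}{n!}
&&\text{if $M-cL$ is nef.}\label{lower}
\end{align}
The main point is that, modulo $p$, the sections of about $cqL$ span $\OO_x/\mm_x^{[q]}$ at a general point. In the language of Musta\c t\u a and Schwede \cite{MS}, this is a lower bound for a Frobenius--Seshadri constant.

\smallskip
{\bf Step 1. The data.}
Let $A_0\subset\mathbb C$ be a finitely generated ring over which $X$, $L$ and $M$ have models. We may assume that the model of $X$ is smooth and projective with geometrically integral fibres, that $m_0L$ is free on it, and that $h^0(K+M)$ is constant on the fibres.

Take $x\in U$ and $\Delta\sim_\QQ c'L$ as in \ref{admissible}, with $x$ outside all proper closed subsets defined over the algebraic closure of the fraction field of $A_0$. Write $\Delta=\frac1m\dv(s)$, where $s\in H^0(mc'L)$ and $m_0$ divides $mc'$. Choose $z_0,\dots,z_n\in H^0(m_0L)$ such that $z_0(x)\ne0$ and $z_1,\dots,z_n$ generate $\mm_x$.

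Let $E$ be an lc place of $(X,\Delta)$ with centre $\{x\}$. Its log discrepancy with respect to $X$ is $\ord_E\Delta$. Choose a rational $\theta\in(0,1)$ so close to $1$ that $b=(1-\theta)\ord_E\Delta$ satisfies $c'+bm_0<c$. The pair $(X,\theta\Delta)$ is klt at $x$. The triple $(X,\theta\Delta,\mm_x^b)$ is not, because $\ord_E\mm_x\ge1$.

Write $\theta/m=\alpha/\rho$ and $b=\beta/\rho$ with positive integers $\alpha,\beta,\rho$. Thus, at $x$, the multiplier ideal of $(s^\alpha)^{1/\rho}$ is trivial and that of $(s^\alpha\mm_x^\beta)^{1/\rho}$ is not.

\smallskip
{\bf Step 2. Reduction modulo $p$.}
Spread out $x$, $s$ and the $z_i$ over a finitely generated ring $A\supset A_0$. By the choice of $x$, the morphism $\Spec A\to X_{A_0}$ which it defines is dominant. After localizing $A$, this morphism is flat, the $z_i$ keep their properties in every fibre, and \ref{known}(a) applies to both ideals at every closed point.

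Let $\Bbbk$ be the algebraic closure of the residue field at a closed point of $\Spec A$, and let $p$ be its characteristic. Put $X'=X_{A_0}\otimes\Bbbk$, and let $T$ be an irreducible component of $\Spec(A\otimes_{A_0}\Bbbk)$. By flatness $T$ dominates $X'$. Each closed point of $T$ gives a point of $X'$ and sections on $X'$, which we still call $x$, $s$, $z_i$.

Put $e=\lceil q/\rho\rceil$. For all large $q$ we have
\begin{equation}\label{socle}
s^{\alpha e}\notin\mm_x^{[q]},\qquad s^{\alpha e}\,\mm_x^{\beta e}\subset\mm_x^{[q]}
\end{equation}
on a dense open subset of $T$, which may depend on $q$. Indeed, the second condition holds at every closed point. The first is an open condition, and it holds at one fixed closed point for all large $q$.

At a point where \eqref{socle} holds, take a monomial $g$ in $z_1,\dots,z_n$ of maximal degree with $s^{\alpha e}g\notin\mm_x^{[q]}$. Its degree is less than $\beta e$, and $s^{\alpha e}g$ spans the one-dimensional socle of $\OO_x/\mm_x^{[q]}$. This product is a section of $lL$, where $m_0$ divides $l$ and
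$$l\le(\alpha mc'+\beta m_0)e\le(c'+bm_0)q+O(1).$$

Let $N$ be the largest multiple of $m_0$ not exceeding $cq$. For large $q$ we have $l\le N$, and we may multiply by a power of $z_0$. We conclude:
\begin{itemize}
\item[$(*)$] for a dense set of closed points $x\in X'$, the image of $H^0(X',NL)$ in $\OO_x/\mm_x^{[q]}$ contains the socle.
\end{itemize}

\smallskip
{\bf Step 3. From the socle to everything.}
Let $\Spec\Gamma\subset X'$ be an open set on which $L$ is trivial and which has \'etale coordinates $\xi_1,\dots,\xi_n$. The monomials $\xi^\nu$ with $0\le\nu_i<q$ form a basis of $\Gamma$ over $\Gamma^q$.

Regard $\Gamma\otimes_{\Gamma^q}\Gamma$ as a free $\Gamma$-module through the first factor. Its fibre at a closed point $x$ is $\OO_x/\mm_x^{[q]}$. The socle of every such fibre is spanned by the value of
$$\zeta=\prod_{i=1}^n(\xi_i\otimes1-1\otimes\xi_i)^{q-1}
=\sum_\nu\xi^\nu\otimes\xi^{(q-1,\dots,q-1)-\nu}.$$

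The elements $1\otimes u$, for $u\in H^0(X',NL)$, span a subbundle over a dense open set. By $(*)$, this subbundle contains $\zeta$ at a dense set of points, hence at the generic point. Let $\mathbb F$ be the function field of $X'$ and let $V\subset\mathbb F$ be the $\mathbb F^q$-span of the sections $u$. We have shown that $\zeta\in\mathbb F\otimes_{\mathbb F^q}V$. Comparing the coefficients of the basis $\xi^\nu$ in the first factor, we see that $V$ contains every $\xi^\nu$. So $V=\mathbb F$.

Let $F:X'\to X'$ be the $q$-th power Frobenius morphism. Choosing a basis of $V$ among the sections, we obtain a map of vector bundles
\begin{equation}\label{frob}
\OO_{X'}^{\oplus q^n}\longrightarrow F_*\OO_{X'}(NL)
\end{equation}
which is generically an isomorphism.

\smallskip
{\bf Step 4. Counting sections.}
Tensor \eqref{frob} with $\OO(M)$. Semicontinuity and the projection formula give
$$q^nh^0(X,M)\le h^0(X',qM+NL)\le h^0(X',q(M+cL))+O(q^{n-1}).$$
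The last step uses $0\le cq-N<m_0$. Divide by $q^n$, let $q\to\infty$, and apply \ref{known}(b) on $X'$. This proves \eqref{upper}.

Next apply $\mathcal Hom(\,\cdot\,,\omega_{X'})$ to \eqref{frob}. Duality for the finite morphism $F$ gives an injection $F_*\omega_{X'}(-NL)\to\omega_{X'}^{\oplus q^n}$. Tensoring with $\OO(M)$ and using semicontinuity again, we get
$$h^0(X,K_X+qM-NL)\le q^nh^0(X',K_{X'}+M)=q^nh^0(X,K_X+M).$$
If $M-cL$ is nef, the left side equals $(M-cL)^nq^n/n!+O(q^{n-1})$ by asymptotic Riemann--Roch \cite[Corollary 1.4.41]{Laz}. This proves \eqref{lower}.
\end{setup}

\begin{setup}{\bf A problem at a general point.}
The bound for $c_2$ will be quadratic in $c$. To reach the exponent $2$, we therefore need an admissible integer which is linear in $n$.
\end{setup}

\section{\bf The cutting down problem at a general point}

\begin{thm}\label{cut}
The integer $8n$ is admissible.
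\end{thm}

When $L$ is ample, a linear bound at every point is due to J. Han \cite{Han}. We need $L$ to be only big and semiample, but we are free to move the point. This allows a short proof, which combines Helmke's induction \cite{Hel} with the passage to a general point of an lc centre, as in \cite[\S6]{Kol}.

Let $\Delta$ be an effective $\QQ$-divisor with $(X,\Delta)$ lc at $x$. We use the following facts.

\begin{itemize}
\item There is a smallest lc centre $W$ through $x$, where we put $W=X$ if the pair is klt at $x$. It is normal with rational singularities at $x$. See \cite{Kaw} and \cite[Theorem 7.2]{FG}.

\item A rational singularity of dimension $w>0$ and embedding dimension $v$ has multiplicity at most $\binom{v-1}{w-1}$. See \cite[Theorem 3.1]{HW}.

\item The summation formula of Musta\c t\u a and Takagi holds in the form given in \cite{JM}:
$$\JJ(\Delta,(\fa_1+\fa_2)^\alpha\fb^\beta)
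=\sum_{0\le\lambda\le\alpha}\JJ(\Delta,\fa_1^\lambda\fa_2^{\alpha-\lambda}\fb^\beta).$$
\end{itemize}

The {\it deficit} of $\Delta$ at $x$ is the largest number $\delta\ge0$ such that $(X,\Delta,\mm_x^\delta)$ is lc at $x$.

\begin{lem}\label{restrict}
Let $\Delta$ and $W$ be as above, and let $\fa,\fb$ be non-zero ideals. If $(X,\Delta,(I_W+\fa)^\alpha\fb^\beta)$ is lc at $x$, then so is $(X,\Delta,\fa^\alpha\fb^\beta)$.
\end{lem}

\begin{proof}
We may assume $W\ne X$. Let $E$ be an lc place with centre $W$. For $0<\theta<1$ the ideal $\JJ(\theta\Delta,(I_W+\fa)^{\theta\alpha}\fb^{\theta\beta})$ is trivial at $x$. Hence so is one term of the summation formula. This means that
$$(X,\theta\Delta,I_W^\lambda\,\fa^{\theta\alpha-\lambda}\,\fb^{\theta\beta})$$
is klt at $x$ for some $\lambda\in[0,\theta\alpha]$. Testing this on $E$ gives $\lambda<(1-\theta)\ord_E\Delta$. Now drop the factor $I_W^\lambda$ and let $\theta\to1$.
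\end{proof}

\begin{lem}\label{half}
Let $(X,\Delta_0)$ be lc at $x\in U$. Assume that its smallest lc centre $W_0$ through $x$ is smooth at $x$, of dimension $w_0>0$. Then there is an effective $\QQ$-divisor $G\sim_\QQ\gamma L$ with $\gamma\le4w_0$, such that $(X,\Delta_0+G)$ is lc at $x$ and its smallest lc centre through $x$ has dimension at most $w_0/2$.
\end{lem}

\begin{proof}
1) Write $\mm_x=I_{W_0}+(\xi_1,\dots,\xi_{w_0})$, where the $\xi_i$ are part of a system of coordinates. Let $\delta_0$ be the deficit of $\Delta_0$. By Lemma \ref{restrict}, $(X,(\xi_1,\dots,\xi_{w_0})^{\delta_0})$ is lc at $x$. Hence $\delta_0\le w_0$.

2) Suppose that $\Delta_i\ge\Delta_0$ has been constructed and is lc at $x$. Let $\delta_i$ be its deficit and $W\subset W_0$ its smallest lc centre through $x$. Assume $w=\dim W>w_0/2$. The embedding dimension of $W$ at $x$ is at most $w_0$, so
$$\mult_xW\le\binom{w_0-1}{w-1}<4^w .$$
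For $m$ divisible by $4m_0$, the length of $\OO_{W,x}/\mm_x^{m/4}$ is
$$\frac{\mult_xW}{4^w}\cdot\frac{m^w}{w!}+O(m^{w-1}).$$
For large $m$ this is less than \eqref{rank}. So there is a section $s\in H^0(X,mL)$ with $s|_W\ne0$ and $s\in I_W+\mm_x^{m/4}$.

3) Put $D=\frac1m\dv(s)$. Let $\gamma_i$ be the largest number such that $\Delta_{i+1}=\Delta_i+\gamma_iD$ is lc at $x$. It is finite because $x\in D$, and it is rational. Some lc centre of $\Delta_{i+1}$ through $x$ lies in $D$, whereas $W$ does not. Therefore the smallest lc centre of $\Delta_{i+1}$ through $x$ is strictly contained in $W$.

4) The triple $(X,\Delta_i,(s)^{\gamma_i/m}\mm_x^{\delta_{i+1}})$ is lc at $x$. It stays lc if $(s)$ is enlarged to $I_W+\mm_x^{m/4}$. By Lemma \ref{restrict}, $(X,\Delta_i,\mm_x^{\gamma_i/4+\delta_{i+1}})$ is lc at $x$. That is,
$$\gamma_i\le4(\delta_i-\delta_{i+1}).$$

By 3) the dimension is at most $w_0/2$ after finitely many steps. By 4) and 1) we have $\sum\gamma_i\le4\delta_0\le4w_0$.
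\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
Let $Z$ be a countable union of proper closed subsets. We may assume $Z\supset X\setminus U$. Start with $\Delta=0$ and any $x\notin Z$, and apply Lemma \ref{half}.

If the resulting centre $W$ has positive dimension, replace $x$ by a very general point of $W$. Since $W$ contains a point outside $Z$, the new point is again outside $Z$. At the new point the pair is lc, $W$ is smooth, and $W$ is the smallest lc centre. So Lemma \ref{half} applies again.

The process ends with a centre which is a point. The divisor obtained is $\QQ$-linearly equivalent to $c'L$, where $c'<4(n+\frac n2+\frac n4+\cdots)=8n$.
\end{proof}

\section{\bf The Noether inequality}

We prove a bound for all Todd numbers. Put
$$C_0=2\cdot10^5,\qquad\lambda_j=\log(en/j)\ge1\quad(1\le j\le n),$$
where from now on $e$ is the base of the natural logarithm. No effort has been made to optimize $C_0$.

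\begin{thm}\label{todd}
Let $X$ be a smooth projective $n$-fold and $L$ a nef and big divisor. Let $a\ge0$ be an integer such that $aL-K_X$ is nef. Then, for $1\le j\le n$,
$$|\td_j\cdot L^{n-j}|\le\frac{(C_0(n+a))^j}{j!}\,\lambda_j^{\,j-1}\,L^n .$$
\end{thm}

The logarithm enters only through the next lemma. It is of the same nature as the weighted Markov inequalities of Nevai and Totik \cite{NT}.

\begin{lem}\label{poly}
Let $f(z)=1+f_1z+\dots+f_nz^n$ be a real polynomial with
$$(1-|z|)^n\le f(z)\le(1+|z|)^n\qquad\text{for }z\in[-1,1].$$
Then $|f_j|\le(e^8n)^j\lambda_j^{\,j-1}/j!$ for $1\le j\le n$.
\end{lem}

\begin{proof}
Put $R(z)=(f(z)-1)/(nz)$. We may assume $R\ne0$. On $[-1,1]$ we have $|R(z)|\le(1+|z|)^{n-1}\le2^{n-1}$. For real $z$ with $|z|\ge1$, Chebyshev's inequality then gives $|R(z)|\le2^{n-1}(2|z|)^{n-1}$. Hence $|R(z)|\le(1+4|z|)^n$ on the whole real line.

Let $z=u+iv$ with $|z|=r\le1$. Every non-zero polynomial satisfies the Poisson inequality
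$$\log|R(z)|\le\frac1\pi\int_{-\infty}^\infty\log|R(u+vt)|\,\frac{dt}{1+t^2},$$
as one checks on linear factors. We have $|u+vt|\le r\sqrt{1+t^2}$. Substitute $t=\cot\vartheta$ and use $\sin\vartheta\ge2\vartheta/\pi$ on $[0,\frac\pi2]$. This yields
\begin{align*}
\log|R(z)|&\le n\int_0^1\log\Bigl(1+\frac{4r}y\Bigr)dy\\
&=n\log(1+4r)+4nr\log\Bigl(1+\frac1{4r}\Bigr)
\le4nr\Bigl(2+\log\frac1r\Bigr).
\end{align*}

Take $r=j/(n\lambda_j)$. Then $2+\log\frac1r=1+\lambda_j+\log\lambda_j\le2\lambda_j$, so $|R|\le e^{8j}$ on the circle $|z|=r$. Cauchy's estimate gives $|f_j|\le ne^{8j}(n\lambda_j/j)^{j-1}$. Finally, $j!\le j^{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{todd}]
The divisor $(a+1)L-K_X$ is nef and big, so $L$ is semiample by the base point free theorem. By Theorem \ref{cut}, the inequalities \eqref{upper} and \eqref{lower} hold with $c=8n$. Put $\tau_j=\td_j\cdot L^{n-j}/d$ and
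$$P(t)=\frac{n!}d\chi(X,tL)=\sum_{j=0}^n\frac{n!}{(n-j)!}\,\tau_j\,t^{n-j}.$$

\smallskip
{\bf Step 1. Integer arguments.}
Let $b=a+8n$ and let $k\ge b$ be an integer. The Kawamata--Viehweg vanishing theorem and Serre duality give
$$\chi(kL)=h^0(kL),\qquad(-1)^n\chi(-kL)=h^0(K_X+kL).$$
Apply \eqref{upper} to $M=kL$ and to $M=K_X+kL$, using $K_X\cdot L^{n-1}\le ad$. Apply \eqref{lower} to $M=kL$ and to $M=kL-K_X$. In the last case $M-8nL=(k-b)L+(aL-K_X)$ is nef, and its top power is at least $(k-b)^nd$. Altogether,
\begin{equation}\label{integers}
(|k|-b)^n\le(\operatorname{sgn}k)^nP(k)\le(|k|+b)^n
\end{equation}
for all integers $k$ with $|k|\ge b$.

\smallskip
{\bf Step 2. Real arguments.}
We average with Schoenberg's spline \cite{Sch}. Let $\psi$ be the convolution of $n+1$ copies of the indicator function of $[-\frac12,\frac12]$. It is continuous, non-negative and supported in $[-n,n]$. Define the polynomial
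$$Q(y)=\int P(u)\psi(y-u)\,du .$$

The Fourier transform $(\sin\pi\xi/\pi\xi)^{n+1}$ of $\psi$ vanishes to order $n+1$ at the non-zero integers. Since $\deg P\le n$, the Fourier transform of $u\mapsto P(u)\psi(y-u)$ vanishes there too. So the periodization of this function is constant, and
$$Q(y)=\sum_{k\in\mathbb Z}P(k)\psi(y-k).$$
The same argument gives $\sum_k\psi(y-k)=1$.

Thus $Q(y)$ is a convex combination of values $P(k)$ with $|k-y|\le n$. Put $B=a+9n$. By \eqref{integers},
$$(|y|-B)^n\le(\operatorname{sgn}y)^nQ(y)\le(|y|+B)^n$$
for all real $y$ with $|y|\ge B$. Hence Lemma \ref{poly} applies to $f(z)=(z/B)^nQ(B/z)$.

Write $Q(y)=\sum_j\frac{n!}{(n-j)!}\sigma_jy^{n-j}$, so that $\sigma_0=1$. Since $n!/(n-j)!\ge(n/e)^j$, the lemma gives
\begin{equation}\label{sigma}
|\sigma_j|\le\frac{(e^9B)^j}{j!}\,\lambda_j^{\,j-1}\qquad(1\le j\le n).
\end{equation}

\smallskip
{\bf Step 3. Undoing the average.}
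Let $S(z)=\sinh(z/2)/(z/2)$. Then $Q=S(\partial_y)^{n+1}P$, so
$$\sum_j\tau_jz^j\equiv S(z)^{-n-1}\sum_j\sigma_jz^j\pmod{z^{n+1}}.$$
For $|z|\le1$ we have $|S(z)-1|\le|z|^2/20$, whence $|S(z)^{-n-1}|\le e^{n|z|}$. By Cauchy's estimate on the circle $|z|=i/n$, the $i$-th coefficient of $S^{-n-1}$ has absolute value at most $(en)^i/i!$ for $i\le n$.

For $1\le l\le j$ we have $\lambda_l=\lambda_j+\log(j/l)\le\lambda_j\,j/l$. Hence $\lambda_l^{\,l-1}\le e^j\lambda_j^{\,j-1}$. With \eqref{sigma} this gives
$$|\tau_j|\le e^j\lambda_j^{\,j-1}\sum_{l=0}^j\frac{(e^9B)^l}{l!}\cdot\frac{(en)^{j-l}}{(j-l)!}
=\frac{(e^{10}B+e^2n)^j}{j!}\,\lambda_j^{\,j-1}.$$
Since $9e^{10}+e^2<C_0$, the theorem follows.
\end{proof}

\begin{setup}\label{examples}{\bf Examples.}
Let $X\to\PP^n$ be the double cover branched along a smooth hypersurface of degree $2r$, and let $L$ be the pull-back of a hyperplane. Then $K_X=(r-n-1)L$, and $mL$ is very ample only for $m\ge r$. The values $r=n+2$, $n$, $n+1$ give the three cases of Theorem \ref{main}.

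From $c(X)=(1+L)^{n+1}(1+rL)/(1+2rL)$ we get
$$\frac{c_2(X)\cdot L^{n-2}}{L^n}=\frac{(n+1-r)^2+3r^2-n-1}2 .$$
In all three cases this is asymptotic to $\frac32n^2$. For $r=n+2$ it equals $\frac12(3n^2+11n+12)$.

The Hilbert polynomial is $\binom{t+n}n+\binom{t+n-r}n$. Put $u_l=l+\frac{r-n-1}2$ for $1\le l\le n$. These numbers are positive and their sum is $nr/2$. At $t=\frac{r-n-1}2+iy$ with $y>0$, the polynomial takes the value
$$\frac{2i^n}{n!}\operatorname{Re}\prod_{l=1}^n(y+iu_l).$$
It vanishes when $\sum_l\arctan(u_l/y)=\pi/2$. This sum tends to $0$ as $y\to\infty$. If $n\ge4$, it is at least $\pi/2$ at $y=nr/4$, because $\arctan u\ge\pi u/4$ on $[0,1]$. So there is a root with imaginary part at least $n^2/4$.
\end{setup}

\begin{setup}{\bf Proof of the main results.}\end{setup}

\begin{proof}
Theorem \ref{sections} is \eqref{upper} combined with Theorem \ref{cut}.

In the three cases of Theorem \ref{main}, the divisor $L-K_X$ is nef, so Theorem \ref{todd} applies with $a=1$. We have $12\td_2=K_X^2+c_2$ and $K_X^2\cdot L^{n-2}\ge0$. Taking $j=2$ gives
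$$c_2(X)\cdot L^{n-2}\le6\,C_0^2\,(n+1)^2\log(en/2)\,L^n .$$
The lower bound for $N_n$ was obtained in \ref{examples}.

For Corollary \ref{roots}, let $|t|\ge2C_0\,n(n+1)\log(en)$. Theorem \ref{todd} gives
$$\Bigl|\frac{P(t)}{t^n}-1\Bigr|\le\sum_{j\ge1}\frac{2^{-j}}{j!}<1,$$
so $t$ is not a root. The case $j=n$ gives $|\chi(\OO_X)|\le(2eC_0)^nL^n$.
\end{proof}

\begin{rem}
The loss of $\log n$ comes from Lemma \ref{poly}, which sees only the size of the Hilbert polynomial on the real axis. We know no varieties which account for it. We expect the double covers of \ref{examples} to be asymptotically extremal:
\end{rem}

\begin{conj}
One has $\displaystyle\lim_{n\to\infty}N_n/n^2=\tfrac32$.
\end{conj}

\begin{thebibliography}{99}

\bibitem{BGM} P. Belmans, S. Galkin, S. Mukhopadhyay, {\it Examples violating Golyshev's canonical strip hypotheses}, Exp. Math. 31 (2022).

\bibitem{BMS} M. Blickle, M. Musta\c t\u a, K. E. Smith, {\it Discreteness and rationality of $F$-thresholds}, Michigan Math. J. 57 (2008).

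\bibitem{Braun} B. Braun, {\it Norm bounds for Ehrhart polynomial roots}, Discrete Comput. Geom. 39 (2008).

\bibitem{DS} R. Du, H. Sun, {\it Inequalities of Chern classes on nonsingular projective $n$-folds with ample canonical or anti-canonical line bundles}, J. Differential Geom. 122 (2022).

\bibitem{FG} O. Fujino, Y. Gongyo, {\it On canonical bundle formulas and subadjunctions}, Michigan Math. J. 61 (2012).

\bibitem{Gol} V. Golyshev, {\it The canonical strip, I}, preprint (2009).

\bibitem{Han} J. Han, {\it A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem{HY} N. Hara, K. Yoshida, {\it A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{Hel} S. Helmke, {\it On Fujita's conjecture}, Duke Math. J. 88 (1997).

\bibitem{Hu} Y. Hu, {\it Inequality for Gorenstein minimal 3-folds of general type}, Comm. Anal. Geom. 26 (2018).

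\bibitem{HW} C. Huneke, K. Watanabe, {\it Upper bound of multiplicity of $F$-pure rings}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{Hunt} B. Hunt, {\it Complex manifold geography in dimension 2 and 3}, J. Differential Geom. 30 (1989).

\bibitem{JM} S.-Y. Jow, E. Miller, {\it Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008).

\bibitem{Kaw} Y. Kawamata, {\it On Fujita's freeness conjecture for 3-folds and 4-folds}, Math. Ann. 308 (1997).

\bibitem{Kol} J. Koll\'ar, {\it Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1 (1997).

\bibitem{KM} J. Koll\'ar, T. Matsusaka, {\it Riemann--Roch type inequalities}, Amer. J. Math. 105 (1983).

\bibitem{Laz} R. Lazarsfeld, {\it Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LZ} P. Li, F. Zheng, {\it Chern class inequalities on polarized manifolds and nonnegativity}, Int. Math. Res. Not. (2022).

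\bibitem{MS} M. Musta\c t\u a, K. Schwede, {\it A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).

\bibitem{NT} P. Nevai, V. Totik, {\it Weighted polynomial inequalities}, Constr. Approx. 2 (1986).

\bibitem{Sch} I. J. Schoenberg, {\it Contributions to the problem of approximation of equidistant data by analytic functions}, Quart. Appl. Math. 4 (1946).

\bibitem{TakF} Satoshi Takagi, {\it Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. 47 (2007).

\end{thebibliography}

\end{document}
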